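\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\fC}{\mathfrak C}
\newcommand{\La}{\Lambda}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\wt}{\widetilde}

\title{On the hidden layer of the stationary open KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The stationary measure of the open KPZ equation is a marginal of an explicit law of two interacting Brownian paths. We identify the second path as $\log(Z\partial_x\ph)$, where $\log Z$ is the solution and $\ph$ is the quenched probability that the directed polymer reaches the right wall before the left one. We prove a Burke theorem: after reversal of time and of sign, the second path solves the same equation, driven by an explicit new white noise. We also find the exact quenched large deviations for the number of passages of the polymer between the walls. These results hold for all real boundary parameters. For positive parameters, the mean rate of passages is given by the variance of a continuous dual Hahn variable.
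\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the stationary state of the open KPZ equation on $[0,L]$ with boundary parameters $u,v\in\RR$. As in \cite{CS}, a solution is $h=\log Z$, where
\begin{equation}\label{SHE}
\partial_tZ=\tfrac12\partial_x^2Z+Z\xi,\qquad
\partial_xZ|_{x=0}=(u-\tfrac12)Z,\qquad
\partial_xZ|_{x=L}=-(v-\tfrac12)Z,
\end{equation}
and $\xi$ is space-time white noise. Corwin and Knizel \cite{CK} constructed stationary measures for the increments of $h$. For $u+v>0$ they expressed the Laplace transforms through the continuous dual Hahn process, which Bryc \cite{Bryc} extended to all real times. Inversion of these transforms in \cite{BKWW,BLD} led to the following description. Reweight the law of two independent standard Brownian motions $B_1,B_2$ by
\begin{equation}\label{known}
e^{vY(L)}\Big(\int_0^Le^{Y(x)}\dd x\Big)^{-u-v},\qquad Y=B_2-B_1.
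\end{equation}
Then $B_1$ has the stationary law of $h(t,\cdot)-h(t,0)$. This is now known for all $u,v$ by \cite{DGR}; see also \cite{BCY,SY}. In particular, the stationary height is the sum of the Brownian motion $(B_1+B_2)/2$ and the independent process $-Y/2$. Decompositions of this kind go back to \cite{DEL}.

The description involves two paths, while equation \eqref{SHE} displays only one. For lattice polymers, Ref.~\cite{BCY} constructs auxiliary dynamics of both layers. As far as we know, the second layer has not been identified with a quantity attached to the KPZ equation itself. We do this here. Let $\ph(t,x)$ be the probability, given the noise, that the polymer started at $(t,x)$ hits $L$ before $0$. We prove that the increments of
\begin{equation}\label{layers-intro}
\log Z(t,\cdot)\qquad\text{and}\qquad\log\big(Z\,\partial_x\ph\big)(t,\cdot)
\end{equation}
have exactly the joint law \eqref{known}. Thus $e^Y/\int e^Y$ is the derivative of the exit probability, the weight \eqref{known} is $\ph'(0)^u\ph'(L)^v$, and the law of the random function $\ph$ is explicit.

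The identification comes with two results about the dynamics. First, we show that
\[
\xi^*=\xi+\partial_x^2\log\big(Z^2\partial_x\ph\big)
\]
is again a white noise, and that $1/(Z\partial_x\ph)$ solves \eqref{SHE} backward in time with this noise. In particular $t\mapsto\ph(t,\cdot)$ is reversible, although the KPZ equation is out of equilibrium. Second, we solve the problem with a third parameter, a weight $w>0$ for each passage of the polymer from one wall to the other. This gives the quenched large deviations of the number of passages for every $L$. For large $L$, their mean rate is asymptotic to $L^{-3/2}/(2\sqrt\pi)$ when $u=v=0$, and to $3/(2(u+v)L^2)$ when $u,v>0$.

The proofs use neither the exclusion process nor the known form of the stationary measure. We split $Z$ into two components according to the wall that the polymer hits first. We then replace the equation by a Markov chain that sweeps the interval alternately to the right and to the left. One sweep is a pair of Brownian queues in tandem, so the Burke theorem of O'Connell and Yor \cite{OY} applies. The boundary parameters enter through a single weight, which can be written in terms of either the input or the output of the queues.

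Several ingredients have precedents. Wronskians as higher layers, and the related formal Darboux transformations, appear in \cite{OW,OC}. Dual weights for the log-gamma polymer are due to \cite{Sep}. Pitman-type transforms give jointly invariant measures on the circle in \cite{CGS}. A change of measure from $u=v=0$, combined with time reversal, is also the strategy of \cite{DGR}, where it is carried out by different means. The case $w=1$ of the growth rate \eqref{gamma} is due to Barraquand \cite{Bar}, who derived it assuming convergence of the log-gamma polymer.

Section~\ref{S2} collects facts about Brownian queues and exponential functionals. Section~\ref{S3} introduces the Markov chain. In Section~\ref{S4} we pass to the limit and prove the Burke theorem, Theorem~\ref{T:stat}. Section~\ref{S5} treats the passages between the walls and their relation to the continuous dual Hahn process. The identification \eqref{layers-intro} is Theorem~\ref{T:exit} in Section~\ref{S6}.

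\section{Brownian queues and exponential functionals}\label{S2}

For a function $f$ on $[0,L]$ we write $\bar f=f-f(0)$, and primes denote derivatives in $x$. The law $\mathrm{Gamma}(\alpha)$ has density $q^{\alpha-1}e^{-q}/\Gamma(\alpha)$, and $\psi=\Gamma'/\Gamma$.

\subsection{Burke's theorem}
We need the theorem of \cite{OY} on a finite interval, and we include its short proof.

\begin{theorem}[O'Connell and Yor]\label{T:OY}
Let $A,S$ be standard Brownian motions on $[0,L]$ and let $q(0)$ be $\mathrm{Gamma}(\alpha)$, all independent. Let $q$ solve
\[
\dd\log q=\dd A-\dd S+(\alpha-q)\dd x.
\]
Then each $q(x)$ is $\mathrm{Gamma}(\alpha)$. The processes $\wt A=A-\overline{\log q}$ and $\wt S=S+\overline{\log q}$ are standard Brownian motions, and $\wt A$, $\wt S$, $q(L)$ are independent.
\end{theorem}

\begin{proof}
The process $\log q$ is a stationary reversible diffusion driven by $A-S$. So $y\mapsto\log q(L-y)$ is the same diffusion, and its driving Brownian motion is independent of $q(L)$. That Brownian motion is
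\[
\log q(L-y)-\log q(L)-\int_{L-y}^L(\alpha-q)\dd x=(\wt A-\wt S)(L)-(\wt A-\wt S)(L-y).
\]
Finally, $\wt A+\wt S=A+S$ is independent of $q$.
\end{proof}

\subsection{The reweighted Brownian paths}
Fix $u,v\in\RR$ and $w>0$. Let $B_1,B_2$ be independent standard Brownian motions, and put
\[
Y=B_2-B_1,\qquad I=\int_0^Le^{Y}\dd x,\qquad F(c,d)=c^ud^ve^{(1-w)(c+d)}.
\]
With $p,r$ two $\mathrm{Gamma}(\alpha)$ variables, independent of each other and of $B_1,B_2$, let
\begin{equation}\label{F}
F_\infty=F\Big(\frac1I,\frac{e^{Y(L)}}I\Big),\qquad
F_\alpha=F\Big(\frac r{1+pI},\frac{pe^{Y(L)}}{1+pI}\Big).
\end{equation}

\begin{lemma}\label{L:UI}
For some $\eps>0$, the variable $F_\infty$ and the variables $F_\alpha$ with $\alpha$ large are bounded in $L^{1+\eps}$, locally uniformly in $(u,v,w,L)$. Moreover, $\E|F_\alpha-F_\infty|\to0$ as $\alpha\to\infty$.
\end{lemma}

\begin{proof}
Any fixed real power of an argument of $F$ in \eqref{F} has bounded expectation for large $\alpha$. By H\"older's inequality it suffices to bound $\E e^{\kappa(c+d)}$ for $0<\kappa<1$.

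Let $X=Y(L)/2$, a centered normal variable of variance $L/2$. After scaling, \cite[Theorem 5.6]{MY} states that for $w\ge1$,
\begin{equation}\label{MY}
\E\big[e^{(1-w)(1+e^{Y(L)})/I}\,\big|\,X\big]
=\exp\frac{X^2-\operatorname{arcosh}^2(w\cosh X)}L .
\end{equation}
The function $\operatorname{arcosh}^2$ extends analytically to $(-1,\infty)$, and the Laplace transform of a positive measure is singular at its abscissa of convergence. So \eqref{MY} holds for all $w>0$. Its right side has finite expectation, which settles the case of $F_\infty$.

For $F_\alpha$, the second argument is at most $e^{Y(L)}/I$. For the first argument we integrate over $r$ and then over $p$:
\begin{multline*}
\E\big[e^{\kappa r/(1+pI)}\,\big|\,Y\big]
=\E\Big[\Big(1+\frac\kappa{1-\kappa+pI}\Big)^{\alpha}\,\Big|\,Y\Big]
\le\frac1{1-\kappa}\E\Big[\Big(1+\frac\kappa{pI}\Big)^{\alpha-1}\,\Big|\,Y\Big]\\
=\frac1{(1-\kappa)\Gamma(\alpha)}\int_0^\infty(p+\kappa/I)^{\alpha-1}e^{-p}\dd p
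\le\frac{e^{\kappa/I}}{1-\kappa}.
\end{multline*}
This reduces the bound to the previous case. The last assertion follows because $p/\alpha$ and $r/\alpha$ tend to $1$ in probability.
\end{proof}

\begin{definition}\label{D:mu}
Let $\fC=\fC_{u,v}(w,L)=\E F_\infty$. We denote by $\mu_{u,v,w}$ the law of $(B_1,B_2)$ reweighted by $F_\infty/\fC$.
\end{definition}

For $w=1$ this is the law \eqref{known}. Reflection of $[0,L]$ shows that $\fC_{u,v}=\fC_{v,u}$. The exponential factor in $F$ was suggested by the boundary terms of M\"obius transformations in the Schwarzian field theory, see \cite{BLW}.

\begin{lemma}\label{L:der}
The function $\fC$ is smooth, and $\fC$, $\partial_L\fC$ are real analytic in $(u,v,w)$. We have
\begin{equation}\label{cov}
\lim_{\alpha\to\infty}\alpha^2\operatorname{Cov}\big(\log(pr),F_\alpha\big)=-\partial_L\fC.
\end{equation}
If $w=1$, then
\begin{equation}\label{contig}
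\partial_L\fC_{u,v}=u^2\fC_{u,v}-(u+v)\fC_{u+1,v}.
\end{equation}
\end{lemma}

\begin{proof}
For $y\in\RR$ and $b\ge0$ let
\[
\Phi(y,b)=\E F\Big(\frac1{b+e^yI},\frac{e^{y+Y(L)}}{b+e^yI}\Big).
\]
By the exponential bound just proved, $\Phi$ is smooth in a one-sided neighborhood of $(0,0)$. There it equals a linear combination of $1,y,y^2,y^3,b,yb$, up to an error of at most $C(y^4+b^2)$. We use this expansion twice. Each time, the event that $(y,b)$ lies outside the neighborhood has exponentially small probability, and it is negligible by Lemma~\ref{L:UI} and H\"older's inequality.

First, the Markov property gives $\fC(w,L+\delta)=\E\Phi\big(Y(\delta),\int_0^\delta e^Y\big)$. As $Y(\delta)$ has variance $2\delta$, the right derivative of $\fC$ in $L$ is
\begin{equation}\label{gen}
(\Phi_{yy}+\Phi_b)(0,0)=\E(\mathcal GF)\big(1/I,e^{Y(L)}/I\big),\qquad
\mathcal G=(c\partial_c)^2-c(c\partial_c+d\partial_d).
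\end{equation}
This is a finite combination of the functions $\fC_{u+i,v+j}$ with coefficients polynomial in $u,v,w$. By Lemma~\ref{L:UI} these functions are continuous, and analytic in $(u,v,w)$. This proves the regularity claims and \eqref{contig}.

Second, $\E[F_\alpha|p,r]=\Phi(y,b)$ with $y=\log(p/r)$ and $b=1/r$. The variables $y$ and $\log(pr)-2\psi(\alpha)$ are of order $\alpha^{-1/2}$ in every $L^m$, and $b$ is of order $\alpha^{-1}$. So the Taylor remainder contributes $O(\alpha^{-5/2})$ to the covariance. For the monomials we use $\operatorname{Cov}(\log(pr),H(p,r))=\partial_\alpha\E H(p,r)$ and
\[
\E y=\E y^3=0,\qquad\E y^2=2\psi'(\alpha),\qquad\E b=(\alpha-1)^{-1},\qquad\E yb=(\alpha-1)^{-2}.
\]
Since $\alpha^2\psi''(\alpha)\to-1$, the limit in \eqref{cov} is $-(\Phi_{yy}+\Phi_b)(0,0)$, and \eqref{gen} completes the proof.
\end{proof}

\section{A Markov chain and its invariant laws}\label{S3}

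By a \emph{profile} we mean a pair
\[
\bZ=(Z_-,Z_+)=\big(Z(1-\ph),Z\ph\big),
\]
where $Z>0$ is continuous on $[0,L]$, and $\ph:[0,L]\to[0,1]$ is $C^1$ with $\ph'>0$. Its two layers and its dual are
\begin{equation}\label{dual}
\La_1=\log Z,\qquad\La_2=\log(Z\ph'),\qquad\bZ^*=\frac{\bZ}{Z^2\ph'}.
\end{equation}
Here $Z^2\ph'$ plays the role of the Wronskian of $Z_-,Z_+$. Duality keeps $\ph$ and sends $(\La_1,\La_2)$ to $(-\La_2,-\La_1)$. In statements about laws and independence, a profile, or a whole trajectory of profiles, is taken up to one multiplicative constant.

The mirror image of a profile is $(Z_+(L-\cdot),Z_-(L-\cdot))$. The mirror image of a path $W$ is $W(L)-W(L-\cdot)$. We call a profile \emph{even} if $\ph(0)>0$ and $\ph(L)=1$, and \emph{odd} if its mirror image is even. The names refer to the times at which the chain visits them.

Let $\alpha$ be large and put $a=\alpha-\frac12$.

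\begin{definition}
Let $W$ be a standard Brownian motion and let $G$ be an independent $\mathrm{Gamma}(\alpha+u)$ variable. The \emph{right sweep} of an even profile $\bZ$ with input $(W,G)$ is the solution of the It\^o equation
\begin{equation}\label{sweep}
\dd\wt\bZ=a(\bZ-\wt\bZ)\dd x+\wt\bZ\,\dd W,\qquad
\wt\bZ(0)=\frac aG\big(Z_-(0)+wZ_+(0),\,0\big).
\end{equation}
The \emph{left sweep} of an odd profile is the mirror image of this operation, with $v$ in place of $u$.
\end{definition}

Put $r=aZ/\wt Z$. By It\^o's formula, \eqref{sweep} is equivalent to
\begin{equation}\label{sweep2}
\dd\wt\La_1=\dd W+(r-\alpha)\dd x,\quad\wt\ph'=r(\ph-\wt\ph),\quad\wt\ph(0)=0,\quad
G=r(0)\big(1+(w-1)\ph(0)\big).
\end{equation}
The difference $\ph-\wt\ph$ is positive at $0$, and its derivative would be $\ph'>0$ at a first zero. So it stays positive, and $\wt\bZ$ is an odd profile. With $p=\ph'/(\ph-\wt\ph)$ we get
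\begin{equation}\label{rp}
\wt\La_1=\La_1-\log(r/a),\qquad\wt\La_2=\La_2-\log(p/a).
\end{equation}
We define the output of the sweep by
\begin{equation}\label{out}
W^*=W+\overline{\log(rp)},\qquad G^*=p(L)\big(1+(w-1)(1-\wt\ph(L))\big).
\end{equation}

An even profile is determined by $\bar\La_1$, $\bar\La_2$ and $p(0)=\ph'(0)/\ph(0)$, and these can be arbitrary. Indeed, with $Y=\bar\La_2-\bar\La_1$ and $I=\int_0^Le^Y$,
\begin{equation}\label{param}
\ph(x)=\frac{1+p(0)\int_0^xe^Y}{1+p(0)I}.
\end{equation}
Let $\bar\La_1,\bar\La_2$ be standard Brownian motions and let $p(0)$ be $\mathrm{Gamma}(\alpha)$, all independent. We denote by $\mu^{\rm even}$ this law reweighted by
\begin{equation}\label{even}
\ph(0)^u\big(1+(w-1)\ph(0)\big)^{-\alpha-u}\,\ph'(L)^ve^{(1-w)\ph'(L)}.
\end{equation}
We denote by $\mu^{\rm odd}$ its mirror image, with $u$ and $v$ interchanged. Both laws are invariant under duality, which only changes the sign of the independent Brownian motion $\bar\La_1+\bar\La_2$.

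\begin{theorem}\label{T:sweep}
Let $\bZ$ have law $\mu^{\rm even}$ and be independent of $(W,G)$.
\begin{enumerate}[(i)]
\item The profile $\wt\bZ$ has law $\mu^{\rm odd}$, the process $W^*$ is a standard Brownian motion, and $G^*$ is $\mathrm{Gamma}(\alpha+v)$. These three are independent.
\item The profile $\bZ^*$ is the left sweep of $\wt\bZ^*$ with input $(W^*,G^*)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We begin with a reference measure under which $\bar\La_1,\bar\La_2,W$ are standard Brownian motions and $p(0),r(0)$ are $\mathrm{Gamma}(\alpha)$, all independent. Let $S=W+\overline{\log r}$. From \eqref{sweep2} we have
\[
\dd S=\dd\La_1+(\alpha-r)\dd x,\qquad\dd\log p=\dd\La_2-\dd\La_1+(r-p)\dd x.
\]
Therefore
\begin{equation}\label{tandem}
\dd\log r=\dd\La_1-\dd W+(\alpha-r)\dd x,\qquad
\dd\log p=\dd\La_2-\dd S+(\alpha-p)\dd x.
\end{equation}
Apply Theorem~\ref{T:OY} to the first equation and then to the second. By \eqref{rp} and \eqref{out}, the increments of $\wt\La_1,\wt\La_2,W^*$ are standard Brownian motions, $r(L),p(L)$ are $\mathrm{Gamma}(\alpha)$, and all five are independent. Since $r(L)=\wt\ph'(L)/(1-\wt\ph(L))$, the law of $\wt\bZ$ is the mirror image of the law of $\bZ$, and $\wt\bZ$, $W^*$, $p(L)$ are independent.

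Now reweight the reference measure by
\begin{equation}\label{key}
F\big(\wt\ph'(0),\ph'(L)\big)
=F\big(r(0)\ph(0),\,\ph'(L)\big)
=F\big(\wt\ph'(0),\,p(L)(1-\wt\ph(L))\big).
\end{equation}
By \eqref{param} this weight is $F_\alpha$, so it is integrable.

The middle expression in \eqref{key} depends only on $\bZ$ and $r(0)$. After reweighting, the conditional density of $r(0)$ given $(\bZ,W)$ is proportional to
\[
r^{\alpha+u-1}e^{-r(1+(w-1)\ph(0))}.
\]
So $G$ is $\mathrm{Gamma}(\alpha+u)$ and $\bZ,W,G$ are independent. Integration over $r(0)$ leaves the weight \eqref{even}. Thus the reweighted measure is the one in the statement of the theorem.

The last expression in \eqref{key} depends only on $\wt\bZ$ and $p(L)$. The mirror image of the same computation gives (i).

For (ii), note that $a\wt Z^*/Z^*=ae^{\La_2-\wt\La_2}=p$. By \eqref{tandem}, $\dd W^*=\dd\La_2+(\alpha-p)\dd x$. Hence
\[
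-\dd\log Z^*=\dd W^*+(p-\alpha)\dd x,\qquad\ph'=p(\ph-\wt\ph),\qquad\ph(L)=1.
\]
Together with the formula for $G^*$, this is the mirror image of \eqref{sweep2}.
\end{proof}

Theorem~\ref{T:sweep} and its mirror image give a chain $(\bZ_n)_{n\in\mathbb Z}$ whose law is invariant under even shifts. The step from $n$ to $n+1$ is a right sweep for even $n$ and a left sweep for odd $n$. Its input $(W_n,G_n)$ is independent of the past, and its output is $(W^*_n,G^*_n)$. The steps before and after time $n$ are conditionally independent given $\bZ_n$, and this property is symmetric in time. So the theorem yields
\begin{equation}\label{rev}
(\bZ^*_{-n},W^*_{-n-1})_{n\in\mathbb Z}\overset{d}=(\bZ_n,W_n)_{n\in\mathbb Z}.
\end{equation}

From now on, a random variable is called $O(\delta)$ if for each $m$ its $L^m$ norm is at most $C_m\delta$ for all large $\alpha$. The constants do not depend on $n$ or on the spatial variables. By Lemma~\ref{L:UI} and H\"older's inequality, a bound of this kind for one sweep needs to be checked only under the reference measure. There the layers are Brownian and $r(x),p(x)$ are $\mathrm{Gamma}(\alpha)$. This gives
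\begin{equation}\label{apriori}
\begin{gathered}
\sup\,(Z/Z(0))^{\pm1}=O(1),\qquad\sup\,(\ph')^{\pm1}=O(1),\qquad\La_i(x)-\La_i(y)=O(|x-y|^{1/2}),\\
(r(x)/a)^{\pm1}=1+O(a^{-1/2}),\qquad(p(x)/a)^{\pm1}=1+O(a^{-1/2}),\\
\ph(x)-\wt\ph(x)=O(a^{-1}),\qquad\wt\bZ(x)-\bZ(x)=Z(0)\,O(a^{-1/2}).
\end{gathered}
\end{equation}
In particular $\ph(0)=O(a^{-1})$. The mirror images of these bounds hold for left sweeps.

\section{A stationary solution with two components}\label{S4}

In the limit $\alpha\to\infty$, both components of $\bZ$ will solve the stochastic heat equation with the same noise, and with the boundary conditions
\begin{align*}
Z_+&=0,&(\partial_x-u+\tfrac12)(Z_-+wZ_+)&=0&&\text{at }x=0,\\
Z_-&=0,&(\partial_x+v-\tfrac12)(wZ_-+Z_+)&=0&&\text{at }x=L.
\end{align*}
We use the weak form of this system. Let $\cD$ be the set of $g=(g_-,g_+)\in C^2([0,L];\RR^2)$ that satisfy the adjoint conditions
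\begin{equation}\label{adj}
g_+(0)=wg_-(0),\quad g_-'(0)=(u-\tfrac12)g_-(0),\quad
g_-(L)=wg_+(L),\quad g_+'(L)=-(v-\tfrac12)g_+(L).
\end{equation}
We write $\langle g,\bZ\rangle=\int_0^Lg\cdot\bZ\,\dd x$.

\begin{definition}
A \emph{stationary solution} consists of a white noise $\xi$ on $\RR\times[0,L]$ and profiles $\bZ(t)$, $t\in\RR$, with the following properties.
\begin{enumerate}[(a)]
\item The layers are jointly continuous in $(t,x)$, and $\ph(t,0)=0$, $\ph(t,L)=1$.
\item The law of $(\bZ,\xi)$ is invariant under shifts of time.
\item For each $s$, the noise after time $s$ is independent of the $\sigma$-field generated by the noise before time $s$ and by $\bZ(t)/Z(s,0)$, $t\le s$.
\item For $s<t$ and $g\in\cD$, with the normalization $Z(s,0)=1$,
\begin{equation}\label{weak}
\langle g,\bZ(t)\rangle-\langle g,\bZ(s)\rangle
=\frac12\int_s^t\langle g'',\bZ(\tau)\rangle\dd\tau+\int_s^t\!\!\int_0^Lg\cdot\bZ\;\xi(\dd\tau,\dd x).
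\end{equation}
\end{enumerate}
\end{definition}

If $w=1$, then test functions with $g_-=g_+$ show that $Z=Z_-+Z_+$ solves \eqref{SHE}.

\begin{theorem}\label{T:stat}
For all $u,v\in\RR$ and $w,L>0$ there is a stationary solution with the following properties.
\begin{enumerate}[(i)]
\item For each $t$, the pair $(\bar\La_1(t,\cdot),\bar\La_2(t,\cdot))$ has law $\mu_{u,v,w}$.
\item The distribution $\xi^*=\xi+\partial_x^2\log(Z^2\ph')$ on $\RR\times(0,L)$ is a white noise, and
\[
\big(\bZ^*(-t,x),\xi^*(-t,x)\big)\overset d=\big(\bZ(t,x),\xi(t,x)\big)
\]
as space-time fields.
\item For all $t,x$, the mean of $\log Z(t+1,x)-\log Z(t,x)$ is
\begin{equation}\label{gamma}
\gamma_{u,v}(w)=-\frac1{24}+\frac12\partial_L\log\fC_{u,v}(w,L).
\end{equation}
\end{enumerate}
\end{theorem}

One sweep will take time $a^{-2}$. We prepare the proof with two estimates for a single sweep. For $g\in\cD$ let
\[
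J_g(\bZ)=\begin{cases}
\big\langle g+\frac{g'}{2a},\bZ\big\rangle+\frac1a\big(g-\frac{g'}{2a}\big)(0)\cdot\bZ(0),&\bZ\text{ even},\\[4pt]
\big\langle g-\frac{g'}{2a},\bZ\big\rangle+\frac1a\big(g+\frac{g'}{2a}\big)(L)\cdot\bZ(L),&\bZ\text{ odd}.
\end{cases}
\]
The corrections to $\langle g,\bZ\rangle$ remove the oscillation between even and odd times. Let $\|g\|$ be the $C^2$ norm.

\begin{lemma}\label{L:step}
For $g\in\cD$,
\begin{equation}\label{step}
J_g(\bZ_{n+1})-J_g(\bZ_n)=\frac{\langle g'',\bZ_{n+1}\rangle}{2a^2}+\frac1a\int_0^Lg\cdot\bZ_n\,\dd W_n+Z_n(0)(m_n+e_n),
\end{equation}
where $m_n=O(\|g\|a^{-3/2})$ has mean zero given the past, and $e_n=O(\|g\|a^{-3})$.
\end{lemma}

\begin{proof}
By symmetry we consider a right sweep. Integrate \eqref{sweep} by parts against $f=g+g'/(2a)$. Since $f-f'/a=g-g'/(2a)-g''/(2a^2)$, we get
\begin{equation}\label{step2}
J_g(\wt\bZ)-J_g(\bZ)=\frac{\langle g'',\wt\bZ\rangle}{2a^2}+\frac1a\int_0^Lf\cdot\wt\bZ\,\dd W
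+\frac1a\Big[f(0)\cdot\wt\bZ(0)-\Big(g-\frac{g'}{2a}\Big)(0)\cdot\bZ(0)\Big].
\end{equation}
By \eqref{apriori} and the Burkholder--Davis--Gundy inequality, replacing $f\cdot\wt\bZ$ by $g\cdot\bZ$ in the It\^o integral gives a term of type $Z(0)m_n$.

Put $A=u-\frac12$. By \eqref{adj}, and because $Z_+(0)=Z(0)O(a^{-1})$,
\[
f(0)\cdot\wt\bZ(0)=\Big(1+\frac A{2a}\Big)\frac aG\,g(0)\cdot\bZ(0),\qquad
g'(0)\cdot\bZ(0)=A\,g(0)\cdot\bZ(0)+Z(0)O(\|g\|/a).
\]
The variable $a/G$ has mean $a/(a+A)$, and its centered part is $O(a^{-1/2})$. The centered part gives a term of type $Z(0)m_n$. What remains of the bracket in \eqref{step2} is $Z(0)O(\|g\|a^{-2})$, since
\[
\Big(1+\frac A{2a}\Big)\frac a{a+A}=1-\frac A{2a}+O(a^{-2}).\qedhere
\]
\end{proof}

\begin{lemma}\label{L:noise}
For $f\in C_c^\infty(0,L)$,
\begin{equation}\label{noise}
\frac1a\int f\,\dd(W_n^*-W_n)=\frac1{a^2}\int f''\log(Z_n^2\ph_n')\,\dd x+\frac{(-1)^n}{a^2}\int f'\,\dd(W_n+W_n^*)+O(a^{-5/2}).
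\end{equation}
\end{lemma}

\begin{proof}
Consider a right sweep under the reference measure, and let $\sigma=\log(r/\alpha)=O(a^{-1/2})$. By \eqref{tandem},
\[
\dd(\sigma^2/2)=\sigma\,\dd(\La_1-W)+\big(1-(r-\alpha)\sigma\big)\dd x.
\]
Integrating against $f'$, whose integral is zero, gives $\int f'(r-\alpha)\sigma\,\dd x=O(a^{-1/2})$. As $(r-\alpha)\sigma=\alpha\sigma^2+O(a^{-1/2})$, it follows that $\int f'\sigma^2\dd x=O(a^{-3/2})$. Since $(r-\alpha)/\alpha=\sigma+\sigma^2/2+O(a^{-3/2})$, we obtain
\[
\int f'\log r\,\dd x=\frac1\alpha\int f'(r-\alpha)\dd x+O(a^{-3/2}).
\]
The same holds for $p$. By \eqref{out}, $\int f\,\dd(W^*-W)=-\int f'\log(rp)\dd x$. It remains to insert
\[
(r+p-2\alpha)\dd x=\dd(\wt\La_1+\La_2)-\dd(W+W^*),
\]
to integrate by parts, and to use $\wt\La_1=\La_1+O(a^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:stat}]
We first prove tightness. Fix $g_0\in\cD$ with strictly positive components, and write
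\[
\hat J_n=J_{g_0}(\bZ_n),\qquad R_n=\hat J_{n+1}/\hat J_n,\qquad U_n=J_g(\bZ_n)/\hat J_n,\qquad\hat\bZ_n=\bZ_n/\hat J_n.
\]
By \eqref{apriori}, the variables $(\hat J_n/Z_n(0))^{\pm1}$ and $R_n^{\pm1}$ are $O(1)$. By Lemma~\ref{L:step}, $R_n-1$ is the sum of a martingale difference that is $O(a^{-1})$ and a term that is $O(a^{-2})$. The same is then true of $\log R_n$. With an extra factor $\|g\|$, it is also true of
\[
U_{n+1}-U_n=\frac1{R_n}\Big(\frac{J_g(\bZ_{n+1})-J_g(\bZ_n)}{\hat J_n}-U_n(R_n-1)\Big).
\]
Let $0<\tau=|n-k|/a^2\le1$. Burkholder's inequality and $U_n=\langle g,\hat\bZ_n\rangle+O(\|g\|/a)$ give
\[
\log(\hat J_n/\hat J_k)=O(\tau^{1/2}),\qquad\langle g,\hat\bZ_n-\hat\bZ_k\rangle=O(\|g\|\tau^{1/2}).
\]
Let one component of $g$ be zero. Let the other be a smooth probability density with support in $(0,L)$, within distance $\eps$ of $x$, and with $\|g\|\le C\eps^{-3}$. By \eqref{apriori},
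\[
\hat\bZ_n(x)-\hat\bZ_k(x)=O(\eps^{-3}\tau^{1/2}+\eps^{1/2}).
\]
With $\eps$ of order $\tau^{1/7}$, the time increments of $\La_1$ and $\ph$ are $O(\tau^{1/14})$. Next, $\ph'$ differs from a difference quotient with step $\eps$ by $O(\eps^{1/2})$. With $\eps$ of order $\tau^{1/21}$ we obtain
\begin{equation}\label{holder}
\La_{i,n}(x)-\La_{i,k}(y)=O\big(\tau^{1/42}+|x-y|^{1/2}\big),\qquad i=1,2.
\end{equation}

Normalize by $Z_0(0)=1$, place $\La_{i,n}$ at time $n/a^2$, and interpolate linearly. By \eqref{holder} and Kolmogorov's criterion, the layers are tight in $C(\RR\times[0,L])$. Each of the sequences $(W_n)$ and $(W_n^*)$ consists of independent Brownian motions, the second one by \eqref{rev}. So the partial sums of $W_n/a$, and those of $W^*_n/a$, converge to Brownian sheets. Take a subsequence along which the layers and the two sheets converge jointly. Let $\xi$ and $\xi^*$ be the white noises of the limiting sheets.

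Since $\ph_n(0)$ and $1-\ph_n(L)$ are $O(a^{-1})$, the limiting layers define profiles that satisfy (a). Properties (b) and (c) pass to the limit.

To get (d), sum \eqref{step} over the steps between times $s$ and $t$. If we stop when $Z_n(0)$ exceeds a fixed level, the error terms sum to $O(a^{-1/2})$. By tightness, their sum therefore tends to zero in probability. In the sum of Wiener integrals, freeze $\bZ_n$ on a time grid of mesh $\delta$. The frozen sum converges to the corresponding elementary integral against $\xi$. The difference is a martingale whose conditional quadratic variation is bounded by a constant times the squared modulus of continuity at scale $\delta$. By tightness and Lenglart's inequality it tends to zero in probability as $\alpha\to\infty$ and then $\delta\to0$. This proves \eqref{weak}.

At time $0$ the pair $(\bar\La_1,\bar\La_2)$ of the chain has the law of $(B_1,B_2)$ reweighted by $F_\alpha$. So Lemma~\ref{L:UI} gives (i).

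The identity in law in (ii) is the limit of \eqref{rev}. To identify $\xi^*$, sum \eqref{noise} over the steps between $s$ and $t$. The second term on the right gives two sums of independent centered normal variables, each $O(a^{-1})$. The errors sum to $O(a^{-1/2})$. In the limit we get $\xi^*-\xi=\partial_x^2\log(Z^2\ph')$.

For (iii), let $M_n=\frac12(\La_{1,n}+\La_{2,n})(0)$. Duality changes the sign of $M_n$, so by \eqref{rev} the increments $M_{n+1}-M_n$ have the same law for even and odd $n$. By \eqref{rp} and \eqref{key}, their mean is
\[
\log a-\psi(\alpha)-\frac{\operatorname{Cov}(\log(pr),F_\alpha)}{2\,\E F_\alpha},
\]
in the notation of Section~\ref{S2}. We have $\psi(a+\frac12)=\log a+1/(24a^2)+O(a^{-4})$. So by \eqref{cov}, this mean multiplied by $a^2$ tends to \eqref{gamma}. Uniform integrability follows from \eqref{holder}, and hence the limit process $M$ has mean increment $\gamma_{u,v}(w)$ per unit time. Finally, $\log Z(t,x)-M(t)$ is stationary and integrable.
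\end{proof}

\begin{remark}
For $w=1$, the first marginal in Theorem~\ref{T:stat}(i) recovers the known stationary measure \eqref{known}. Uniqueness of that measure, and the fact that the stationary solution is a function of the past noise, are proved in \cite{Par}, where $L=1$. Our proofs do not use these facts. We make no claim of uniqueness for $w\ne1$.
\end{remark}

\section{Passages between the walls}\label{S5}

Let $\beta$ be a Brownian motion on $[0,L]$ started at $x$ and reflected at both ends, so that $\beta-\ell^0+\ell^L$ is a Brownian motion. Put
\[
V_\tau=\exp\big(-(u-\tfrac12)\ell^0_\tau-(v-\tfrac12)\ell^L_\tau\big).
\]
Let $N_\tau$ be the number of passages of $\beta$ from one wall to the other that are completed by time $\tau$. The variables $\ell^0_\tau,\ell^L_\tau,N_\tau$ have all exponential moments, uniformly in $x$.

For $s<t$ and a functional $H$ of $\beta|_{[0,t-s]}$ with finite moments, the polymer partition function is
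\[
\cZ^x_{s,t}[H]=\E_x\Big[H\,V_{t-s}:\!\exp\!:\Big(\int_0^{t-s}\xi(t-\tau,\beta_\tau)\dd\tau\Big)\Big].
\]
As usual, the Wick exponential is defined by its Wiener chaos series, which converges in $L^2$; see \cite{AKQ,QRV} for this construction. The map $H\mapsto\cZ^x_{s,t}[H]$ is linear. It is also positive, because conditioning on finitely many Fourier coefficients of $\xi$ turns the Wick exponential into an ordinary one.

Let $Z$ be the stationary solution of \eqref{SHE} given by Theorem~\ref{T:stat} with $w=1$. The quenched law $Q_{t,x}$ of the polymer that runs backward from $(t,x)$ is given by the consistent family
\begin{equation}\label{Q}
Q_{t,x}[H]=\frac{\cZ^x_{s,t}[H\,Z(s,\beta_{t-s})]}{Z(t,x)},\qquad s<t.
\end{equation}

\begin{theorem}\label{T:cross}
Let $u,v\in\RR$ and $x\in(0,L)$. Almost surely, for all $w>0$,
\begin{equation}\label{cgf}
\lim_{n\to\infty}\frac1n\log Q_{n,x}\big[w^{N_n}\big]=\frac12\partial_L\log\frac{\fC_{u,v}(w,L)}{\fC_{u,v}(1,L)}.
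\end{equation}
Consequently, almost surely the laws of $N_n/n$ under $Q_{n,x}$ satisfy the large deviation principle with rate function
\[
z\mapsto\sup_{\theta\in\RR}\{\theta z-\gamma_{u,v}(e^\theta)+\gamma_{u,v}(1)\},
\]
and they concentrate at $\nu=\gamma_{u,v}'(1)$.
\end{theorem}

The proof uses a Feynman--Kac formula for the two components. Label the wall $0$ by $-$ and the wall $L$ by $+$. Given $i,j\in\{-,+\}$, list the walls visited by $\beta|_{[0,\tau]}$ in order, and append $i$. If the list starts with $j$, let $H_{ji}$ be $w$ raised to the number of sign changes in the list. Otherwise let $H_{ji}=0$. The matrix $(H_{ji})$ is a multiplicative functional of the path.

\begin{lemma}\label{L:FK}
A stationary solution with parameter $w$ satisfies, for $s<t$ and $x\in(0,L)$,
\begin{equation}\label{FK}
Z_j(t,x)=\sum_{i=\pm}\cZ^x_{s,t}\big[H_{ji}\,Z_i(s,\beta_{t-s})\big]\qquad\text{almost surely}.
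\end{equation}
\end{lemma}

\begin{proof}
Consider the semigroup $(P_\tau f)_j(x)=\sum_i\E_x[V_\tau H_{ji}f_i(\beta_\tau)]$ on $L^2([0,L];\RR^2)$. The transition density of $\beta$ is at most $C\tau^{-1/2}$ for bounded $\tau$. By the Cauchy--Schwarz inequality and the reversibility of $\beta$, the operators $P_\tau$ are locally bounded and their kernels satisfy
\begin{equation}\label{kernel}
\sup_x\int|P_\tau(x,y)|^2\dd y+\sup_y\int|P_\tau(x,y)|^2\dd x\le C\tau^{-1/2}.
\end{equation}

By reversibility, the adjoint semigroup is described as follows. The path $\beta$ carries the label of the last wall it visited, and its weight $V_\tau$ is multiplied by $w$ at each change of label. For $g\in\cD$, apply It\^o's formula to the product of this weight and $g_{\rm label}(\beta_\tau)$. The first and third conditions in \eqref{adj} remove the jumps, and the other two remove the local times. So the adjoint generator equals $\frac12g''$ on $\cD$.

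For large $\lambda$, the map $g\mapsto\lambda g-\frac12g''$ is therefore injective on $\cD$. This is a linear system of total order four with four boundary conditions, so the map is onto $C([0,L];\RR^2)$. Hence $\cD$ is a core. It follows that \eqref{weak} implies the mild equation
\[
\bZ(t)=P_{t-s}\bZ(s)+\int_s^tP_{t-\tau}\big(\bZ(\tau)\,\xi(\dd\tau)\big),
\]
see \cite[Chapter 6]{DZ}. By \eqref{kernel}, localization and Gronwall's lemma, its solution is unique and is given by the Picard series. By the Markov property, this is the chaos series of the right side of \eqref{FK}.

This proves \eqref{FK} for almost every $x$. For fixed $\tau>0$ the kernel is bounded, and it is continuous in $x\in(0,L)$ because it solves the heat equation there. With \eqref{kernel}, this shows that both sides of \eqref{FK} are continuous in probability on $(0,L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:cross}]
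Take the stationary solution with parameter $w$. By the ergodic theorem and Theorem~\ref{T:stat}(iii), $n^{-1}\log Z(n,x)$ converges almost surely to a limit with mean $\gamma_{u,v}(w)$.

The sum $\sum_jH_{ji}$ is $w^N$ or $w^{N+1}$. So by \eqref{FK}, for fixed $s$ the ratio $Z(n,x)/\cZ^x_{s,n}[w^{N_{n-s}}]$ stays between two positive random constants as $n\to\infty$. The limit is therefore measurable with respect to the noise after time $s$, for every $s$. By the zero-one law,
\begin{equation}\label{free}
\lim_{n\to\infty}\frac1n\log\cZ^x_{0,n}\big[w^{N_n}\big]=\gamma_{u,v}(w)\qquad\text{almost surely}.
\end{equation}
This statement involves only the white noise, so we can use it for different $w$ on one probability space. The factor $Z(0,\beta_n)$ in \eqref{Q} is bounded above and below, which gives \eqref{cgf} for rational $w$. Convexity in $\log w$ extends it to all $w$. The limit is finite and differentiable in $\log w$, so the G\"artner--Ellis theorem applies.
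\end{proof}

For $u,v>0$, the entrance law at time $0$ of the continuous dual Hahn process with parameters $u,v$ is, see \cite[Section 4]{Bryc},
\[
\mathfrak p_0(\dd z)=\frac{|\Gamma(u+\ii\sqrt z)\,\Gamma(v+\ii\sqrt z)|^2}{4\pi\sqrt z\,|\Gamma(2\ii\sqrt z)|^2}\,1_{z>0}\,\dd z.
\]
Let $T$ be a random variable with law proportional to $e^{-Lz}\mathfrak p_0(\dd z)$.

\begin{corollary}\label{C:Hahn}
If $u,v>0$, then
\begin{equation}\label{spectral}
\fC_{u,v}(w,L)=\frac{w^{u-v}}{\Gamma(u+v)}\int e^{-Lz}\,{}_2F_1\big(u+\ii\sqrt z,u-\ii\sqrt z;u+v;1-w^2\big)\,\mathfrak p_0(\dd z),
\end{equation}
and
\[
\nu=\frac{\operatorname{Var}T}{u+v}\sim\frac3{2(u+v)L^2}\qquad\text{as }L\to\infty.
\]
If $u=v=0$ and $X$ is a centered normal variable of variance $L/2$, then
\[
\nu=\frac1{2L^2}\E\Big[X\coth X+\frac{X^2}{\sinh^2X}\Big]\sim\frac1{2\sqrt\pi\,L^{3/2}}\qquad\text{as }L\to\infty.
\]
\end{corollary}

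\begin{proof}
Let $X=Y(L)/2$ and $\rho=2e^X/I$. We use Yor's formula, with the Hartman--Watson density in its spectral form; see \cite{MY,BKWW}. It states that $(\rho,X)$ has density $e^{-\rho\cosh X}\vartheta(\rho)/\rho$, where
\[
\vartheta(\rho)=\frac2\pi\int_0^\infty e^{-Lk^2}K_{2\ii k}(\rho)\frac{\dd k}{|\Gamma(2\ii k)|^2}.
\]
Integration over $X$ gives $\fC=2\int_0^\infty(\rho/2)^{u+v}K_{u-v}(w\rho)\vartheta(\rho)\,\dd\rho/\rho$. For $u,v>0$ we can interchange the integrals, as $|K_{2\ii k}|\le K_0$. Then \eqref{spectral} follows from \cite[6.576.4]{GR}:
\begin{multline*}
\int_0^\infty\rho^{u+v-1}K_{2\ii k}(\rho)K_{u-v}(w\rho)\,\dd\rho\\
=\frac{2^{u+v-3}w^{u-v}}{\Gamma(u+v)}\,|\Gamma(u+\ii k)\Gamma(v+\ii k)|^2\,{}_2F_1(u+\ii k,u-\ii k;u+v;1-w^2).
\end{multline*}

At $w=1$ we have $\partial_w\fC_{u,v}=-\fC_{u+1,v}-\fC_{u,v+1}$. So \eqref{contig} and its mirror image give
\[
(u+v)\,\partial_w\log\fC=2\partial_L\log\fC-u^2-v^2.
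\]
Hence $(u+v)\nu=\partial_L^2\log\fC$, which is $\operatorname{Var}T$ by \eqref{spectral}. The density of $\mathfrak p_0$ is asymptotic to a multiple of $\sqrt z$ at $0$ and grows at most polynomially. So $LT$ converges to $\mathrm{Gamma}(3/2)$ with all moments.

For $u=v=0$ we have $\fC=1$ at $w=1$, and \eqref{MY} gives $\nu=-\partial_L\big(\E[X\coth X]/L\big)$. The stated formula follows by scaling, and $\E|X|=\sqrt{L/\pi}$ gives the asymptotics.
\end{proof}

\section{Identification by the exit probability}\label{S6}

We now take $w=1$. Thus $Z$ is the stationary solution of \eqref{SHE}, and $\ph=Z_+/Z$ is the field from Theorem~\ref{T:stat}.

\begin{theorem}\label{T:exit}
Let $u,v\in\RR$, $t\in\RR$ and $x\in(0,L)$. Almost surely, the polymer hits a wall with $Q_{t,x}$-probability one, and
\begin{equation}\label{exit}
\ph(t,x)=Q_{t,x}(\beta\text{ hits }L\text{ before }0).
\end{equation}
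So the exit probability has a version that is $C^1$ in $x$ with positive derivative, and the following hold.
\begin{enumerate}[(i)]
\item At each time, the increments of $\log Z$ and $\log(Z\ph')$ have the joint law \eqref{known}.
\item In the decomposition
\[
h=\tfrac12\log(Z^2\ph')-\tfrac12\log\ph',
\]
the spatial increments of the first term form a Brownian motion of variance $\frac12$, independent of $\ph(t,\cdot)$.
\item The field $1/(Z\ph')(-t,x)$ is a stationary solution of \eqref{SHE} with the same $u,v$, driven by the white noise $\xi^*(-t,x)$. Its exit probability is $\ph(-t,x)$. In particular, the process $t\mapsto\ph(t,\cdot)$ is reversible.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $E_\tau$ be the event that $\beta$ hits no wall by time $\tau$. By \eqref{FK} with $w=1$,
\[
0\le\ph(t,x)-Q_{t,x}(\beta\text{ hits }L\text{ before }0,\text{ by time }\tau)\le Q_{t,x}(E_\tau).
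\]
It suffices to prove that $Q_{t,x}(E_\tau)\to0$.

By \eqref{free}, $\gamma_{u,v}(1)$ is nonincreasing in $u$ and in $v$. We claim that $\gamma_{u+c,v+c}(1)<\gamma_{u,v}(1)$ for some $c>0$. Otherwise, by Lemma~\ref{L:der}, the analytic function $c\mapsto\gamma_{u+c,v+c}(1)$ would be constant on $\RR$. By monotonicity, the growth rate would then be the same for all pairs of boundary parameters. This is false, because $\fC_{-v,v}(1,L)=e^{v^2L}$ for every $v$.

On $E_n$ the weight $V_n$ equals $1$, whatever the boundary parameters. So $\cZ^x_{0,n}[1_{E_n}]$ is at most the total partition function with parameters $u+c,v+c$. By \eqref{free}, $Q_{n,x}(E_n)\to0$ almost surely. By stationarity $Q_{t,x}(E_n)\to0$ in probability, and by monotonicity in $n$ the convergence is almost sure. This proves \eqref{exit}.

Statements (i) and (ii) follow from Theorem~\ref{T:stat}(i), since the weight \eqref{known} does not involve $B_1+B_2$. Statement (iii) follows from Theorem~\ref{T:stat}(ii), since duality does not change $\ph$.
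\end{proof}

As an application, we find the limit law of the exit probability when both walls are repulsive.

\begin{corollary}
Let $u,v>0$ and $0<\theta<1$. As $L\to\infty$, the quenched probability $\ph(t,\theta L)$ converges in law to the $\mathrm{Beta}(u,v)$ distribution.
\end{corollary}

\begin{proof}
Let $Y$ be a Brownian motion of variance $2$ whose starting point is distributed by Lebesgue measure. Weight it by $\exp\big(uY(0)+vY(L)-\int_0^Le^Y\big)$. Integration over $Y(0)$, as in \cite{BLD}, shows that the total mass is $\Gamma(u+v)\fC_{u,v}(1,L)$ and that the increments get the weight \eqref{known}. Normalize this measure. By Theorem~\ref{T:exit}, $\ph(t,x)$ has the law of $A_1/(A_1+A_2)$, where $A_1=\int_0^xe^Y$ and $A_2=\int_x^Le^Y$.

Let $f_{u,x}(z)=\E_z\exp\big(uY(x)-\int_0^xe^Y\big)$, where $\E_z$ refers to the unweighted motion started at $z$. We split the path at $x$ and shift each piece vertically. For $\lambda_1,\lambda_2\ge1$ this gives
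\begin{equation}\label{laplace}
\E e^{-(\lambda_1-1)A_1-(\lambda_2-1)A_2}
=\lambda_1^{-u}\lambda_2^{-v}\,
\frac{\int f_{u,x}(z)\,f_{v,L-x}\big(z+\log(\lambda_2/\lambda_1)\big)\dd z}{\int f_{u,x}(z)\,f_{v,L-x}(z)\,\dd z}.
\end{equation}
Take $x=\theta L$. By \eqref{spectral}, the denominator is of exact order $L^{-3/2}$. So is $\|f_{u,x}\|_2^2=\Gamma(2u)\fC_{u,u}(1,2x)$.

With $\mathcal H=-\partial_z^2+e^z$ we have $f_{v,2\tau}=e^{-\tau\mathcal H}f_{v,\tau}$. The spectral theorem gives, for large $\tau$,
\[
\|\partial_zf_{v,2\tau}\|_2^2\le\langle f_{v,2\tau},\mathcal Hf_{v,2\tau}\rangle\le\tau^{-1}\|f_{v,\tau}\|_2^2\le C\tau^{-5/2}.
\]
By the Cauchy--Schwarz inequality, the shift changes the numerator in \eqref{laplace} by at most $CL^{-2}$. So the ratio tends to $1$. Thus $A_1,A_2$ converge to independent $\mathrm{Gamma}(u)$ and $\mathrm{Gamma}(v)$ variables.
\end{proof}

\end{document}
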